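\documentclass[a4paper,11pt]{article}
\usepackage{amsmath,amssymb,amsthm,geometry}
\numberwithin{equation}{section}
\newtheorem{Thm}{Theorem}[section]
\newtheorem{Prop}[Thm]{Proposition}
\newtheorem{lemm}[Thm]{Lemma}
\theoremstyle{definition}
\newtheorem{rem}[Thm]{Remark}
\newtheorem{Ex}[Thm]{Example}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\Tr}{\mathrm{Tr}}
\newcommand{\eps}{\varepsilon}
\newcommand{\vt}{\vartheta}
\newcommand{\dn}{\delta\hat n}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\se}{\mathsf{e}}
\newcommand{\sk}{\mathsf{k}}
\newcommand{\sq}{\mathsf{q}}
\newcommand{\sE}{\mathsf{E}}
\newcommand{\sG}{\mathsf{G}}
\newcommand{\sB}{\mathsf{B}}
\newcommand{\sT}{\mathsf{T}}
\newcommand{\sO}{\mathsf{O}}

\title{\bfseries Charge-density-wave order in the quantum Holstein model in two and more dimensions}
\author{Claude}
\date{Autonomous unpublished manuscript}

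\begin{document}
\maketitle

\begin{abstract}
We prove that the half-filled Holstein model on $\mathbb Z^d$, $d\ge2$, with quantum dispersionless phonons has charge-density-wave long-range order in the ground state and at low positive temperature. No interaction between the fermions is needed. Order holds for every nonzero coupling once the temperature and the phonon frequency are below a fixed power of the Peierls gap. It also holds for every phonon frequency once the coupling is large. In the first regime the order parameter is close to its mean-field value, and the order survives small translation-invariant local perturbations. The proof is a Peierls argument based on the Gibbs variational principle. It uses neither reflection positivity nor a cluster expansion.
\end{abstract}

\setcounter{tocdepth}{2}
\tableofcontents

\section{Introduction and summary of the results}

\subsection{Overview}

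The Holstein model \cite{Ho} couples the density of lattice fermions to one harmonic oscillator per site. At half-filling, the argument of Peierls predicts that the lattice distorts with period two and that the fermions form a charge-density wave (CDW). That argument treats the oscillators as classical. Whether the order survives their zero-point motion is a basic question about the model, studied at least since the work of Hirsch and Fradkin \cite{HF}. On the square and cubic lattices, simulations indicate that it does \cite{HB,CS}.

For classical fields much is known. Kennedy and Lieb \cite{KL} proved order at every coupling when the field takes two values. For classical oscillators, Lebowitz and Macris \cite{LM} found the ground states at every coupling, and proved order at low temperature for large coupling and $d\ge2$. For quantum oscillators, Freericks and Lieb \cite{FrL} proved that the finite-volume ground state is unique. Benfatto, Gallavotti and Lebowitz \cite{BGL} proved that the weakly coupled spinless chain does not order.

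The existing proofs of order with quantum phonons modify the model. Macris and Piguet \cite{MP} treat strong coupling on the square and cubic lattices with a flux $\pi$ per plaquette and a suitably curved phonon branch, and they leave the standard model open. They also report order at all couplings when the oscillators are replaced by two-level systems. In Miyao's theorems \cite{M1,M2} the order is supported by a nearest-neighbor repulsion. Our starting point is the paper of Miyao, Okida and Tominaga \cite{MOT}. They prove long-range order in the ground state of a fermion-phonon chain with small hopping and an alternating interaction such as $(-1)^{j+1}|j|^{-\alpha}$, $1<\alpha<2$. Their criterion does not involve the fermion-phonon coupling: the order comes from the added interaction.

In this paper we prove long-range order for the unmodified model in every dimension $d\ge2$. To our knowledge this is the first such proof at any coupling. It covers arbitrarily weak coupling, where the order comes from an instability of the Fermi surface.

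The usual fermionic reflection positivity requires flux $\pi$, so it is not available here. We proceed in three steps.
\begin{itemize}
\item[1.] We bound the probability of a domain wall by the free-energy cost of forcing it with an external potential.
\item[2.] We write the Hamiltonian as the phonon kinetic energy plus an exact sum of quasi-local squares.
\item[3.] We bound the cost of a wall from below. To do so we translate one of the two phases by a lattice unit and replace a neighborhood of the wall by the mean-field state.
\end{itemize}
At strong coupling a different and shorter argument replaces the last two steps.

Several ideas are borrowed. Energy estimates were used in quantum Peierls arguments by Fr\"ohlich and Lieb \cite{FL}, and recently by Yin and Lucas \cite{YL} for perturbations of classical magnets. Our sum of squares is an operator form of the concavity inequality of \cite{KL,LM}. Replacing part of a state by a reference state is a tool in the theory of local stability \cite{BDDF,CMS}. We choose the boundary of that part by De Giorgi's slicing argument. Large contours on the torus are grouped as in \cite{BK}.

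\subsection{The fermion-phonon system}

Let $d\ge2$, let $L$ be even, and let $\Lambda=(\mathbb Z/L\mathbb Z)^d$. We write $|x-y|$ for the graph distance, $e_1,\dots,e_d$ for the unit vectors, and $\eps_x=(-1)^{x_1+\dots+x_d}$. Fix $t_1,\dots,t_d>0$. The hopping matrix is $h_{xy}=-t_j$ if $x-y=\pm e_j$, and $h_{xy}=0$ otherwise. Its dispersion relation is $E(k)=-2\sum_jt_j\cos k_j$.

There are $N\ge1$ species of fermions $c_{x\alpha}$. Thus $N=1$ is the spinless model of \cite{MOT}, and $N=2$ describes electrons. The phonon operators are $a_x$. The Hamiltonian is
\begin{equation}\label{H}
H=\sum_{x,y,\alpha}h_{xy}c^*_{x\alpha}c_{y\alpha}+g\sum_x\dn_x(a_x+a_x^*)+\omega\sum_xa_x^*a_x+W,
\qquad \dn_x=\sum_{\alpha=1}^N\big(c^*_{x\alpha}c_{x\alpha}-\tfrac12\big),
\end{equation}
with $g\ne0$ and $\omega>0$. We set
\[
\lambda=2Ng^2/\omega,\qquad v_x=g(a_x+a_x^*),
\]
and regard $\lambda$ and $\omega$ as the independent parameters.

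The Holstein model is the case $W=0$. More generally, we fix $r\in\mathbb N$ and allow perturbations of the following kind.
\begin{description}
\item[(A)] $W=\sum_xW_x$, where the $W_x$ are the translates of a self-adjoint finite sum $W_0=\sum_iw_i\mathcal O_i$. Each $\mathcal O_i$ is a product of at most $r$ operators $c_{y\alpha},c^*_{y\alpha}$ with $|y|\le r$. Each $w_i$ is a continuous function of $(v_y)_{|y|\le r}$, and for some $\eta\ge0$,
\[
\sum_i|w_i|\le N\eta\Big(1+\sum_{|y|\le r}v_y^2\Big).
\]
\end{description}

We denote by $\la\cdot\ra_\Lambda$ the Gibbs state of $H$ at temperature $T$ on the full Fock space. For $T=0$ we take the limit $T\downarrow0$ at fixed $\Lambda$. If $W=0$, particle-hole symmetry gives $\la\dn_x\ra_\Lambda=0$, so the system is half-filled.

The \emph{Peierls gap} $\Delta>0$ is defined by
\begin{equation}\label{gap}
\frac2\lambda=\int_{[-\pi,\pi]^d}\frac{dk}{(2\pi)^d}\,\frac1{\sqrt{E(k)^2+\Delta^2}} .
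\end{equation}
The integral decreases in $\Delta$ and diverges as $\Delta\downarrow0$. Hence there is exactly one solution for each $\lambda>0$. It satisfies $2\Delta\le\lambda\le2(\Delta+\max|E|)$. We put
\[
\delta=\min\{\Delta,\ \Delta^{-1},\ \tfrac12\},\qquad \vt=T+\frac\omega N+\eta .
\]

\subsection{Principal questions}

\begin{description}
\item[Q. 1.] Does the coupling to quantum phonons produce long-range order by itself, at weak as well as at strong coupling?
\item[Q. 2.] Does the order depend on exact particle-hole symmetry, on perfect nesting, or on the absence of Coulomb repulsion?
\end{description}
In the regimes described below, the answer to the first question is yes. Theorem \ref{MainA} shows that the answer to the second is no.

\subsection{Long-range order at arbitrary coupling}

\begin{Thm}\label{MainA}
Assume {\bf (A)}. There is an exponent $K$, depending only on $d$, $r$ and the $t_j$, with the following property. For all $\lambda>0$, $N\ge1$ and $T\ge0$, if $\vt\le\delta^K$, then
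\begin{equation}\label{LROA}
\limsup_{|x|\to\infty}\ \limsup_{L\to\infty}\ \Big|\Big(\frac{\lambda}{N\Delta}\Big)^2\eps_x\la\dn_0\,\dn_x\ra_\Lambda-1\Big|\le\vt^{1/5}\le\frac12 .
\end{equation}
Thus there is CDW long-range order, and its amplitude tends to the mean-field value $N\Delta/\lambda$ as $\vt\to0$.
\end{Thm}

The proof is given in Sections \ref{SecSOS} and \ref{SecWall}.

\begin{Ex}
For small $\Delta$ the integral in \eqref{gap} is at least a constant times $\log(1/\Delta)$. So for small $\lambda$ the Holstein model is ordered whenever $T+\omega\le e^{-C/\lambda}$. On the isotropic square lattice, $E(k)=-4t\cos\frac{k_1+k_2}2\cos\frac{k_1-k_2}2$, and the integral is at least a constant times $\log^2(1/\Delta)$. There the condition improves to $T+\omega\le e^{-C/\sqrt\lambda}$. Both bounds have the form predicted by mean-field theory, with a larger constant $C$.
\end{Ex}

\begin{rem}
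\begin{itemize}
\item[(i)] Condition {\bf (A)} admits Hubbard and finite-range Coulomb terms, a chemical potential, next-nearest-neighbor hopping, phonon dispersion, and a modulation of the hopping by the phonons.
\item[(ii)] The $t_j$ are arbitrary. The theorem therefore applies to arrays of the chains of \cite{MOT}, with no Coulomb term and any nonzero hopping between the chains.
\item[(iii)] The exponent $K$ does not depend on $N$. For any fixed $\lambda$ and $\omega$, the SU($N$) Holstein model \cite{FPBS} is therefore ordered at low temperature when $N$ is large. A large-$N$ theorem for reflection-positive Gross--Neveu models was proved in \cite{FG}.
\end{itemize}
\end{rem}

\subsection{Long-range order at strong coupling}

For large $\lambda$ the frequency need not be small.

\begin{Thm}\label{MainB}
Let $W=0$. There are $\lambda_0>1$ and $T_0>0$, depending only on $d$, $N$ and the $t_j$, with the following property. If
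\begin{equation}\label{strong}
\lambda\ge\lambda_0,\qquad \omega\le\frac{\lambda}{512\log\lambda},\qquad 0\le T\le\frac{T_0}\lambda,
\end{equation}
then $\eps_x\la\dn_0\,\dn_x\ra_\Lambda\ge N^2/8$ for all large $L$ and all $x\in\Lambda$. In particular, for every phonon frequency the Holstein model has CDW long-range order at sufficiently strong coupling.
\end{Thm}

The proof is given in Section \ref{SecStrong}. The temperature scale $1/\lambda$ is that of the second-order interaction between neighboring sites.

\subsection{Remark on what is not proved}

The exponent $K$ is not optimal; one expects order as soon as $T$ and $\omega$ are small compared with $\Delta$. We do not treat the limit $\lambda\to0$ at fixed $\omega$ and $N$. We prove no spectral gap. Our contours are purely spatial, so the method says nothing about $d=1$.

\subsection{Organization}

Section \ref{SecPeierls} reduces long-range order to an inequality between free energies. Section \ref{SecSOS} gives the sum of squares and its local consequences. Sections \ref{SecWall} and \ref{SecStrong} prove the free-energy inequality in the two regimes, and deduce Theorems \ref{MainA} and \ref{MainB}. Appendix \ref{AppCount} contains the counting of contours.

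\section{A variational Peierls argument}\label{SecPeierls}

\subsection{Preliminaries}

We represent the phonons on $L^2(\mathbb R^\Lambda,dv)$, with $p_x=-i\partial/\partial v_x$. Up to an additive constant,
\begin{equation}\label{HS}
H=\kappa\sum_xp_x^2+\sum_x\Big(\frac{Nv_x^2}{2\lambda}+v_x\dn_x\Big)+\sum_{x,y,\alpha}h_{xy}c^*_{x\alpha}c_{y\alpha}+W,\qquad\kappa=\frac{\lambda\omega^2}{2N}.
\end{equation}
For the values of $\eta$ we consider, $|W|$ is at most half the elastic energy plus a constant. So $H$ is defined as a form sum, and $e^{-H/T}$ is of trace class. We assume $T>0$ from now on. All bounds are uniform as $T\downarrow0$, and the case $T=0$ follows.

For a state $\rho$ of finite energy, with entropy $S(\rho)$, put $\cF_X(\rho)=\la X\ra_\rho-TS(\rho)$. The Gibbs variational principle says that
\[
F(X):=-T\log\Tr\,e^{-X/T}=\min_\rho\cF_X(\rho),
\]
and that the minimizer is the Gibbs state of $X$.

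Let $\PP$ be the joint law of the commuting variables $v_x$ in the Gibbs state of $H$. Define $m_x=\eps_xv_x$. Let $\sigma_x=1$ if $m_x\ge0$, and $\sigma_x=-1$ otherwise. We fix a smooth function $\varphi:\mathbb R\to[0,1]$ with $\varphi=1$ on $(-\infty,-\frac12]$ and $\varphi=0$ on $[0,\infty)$.

\subsection{From free energies to probabilities}

\begin{lemm}\label{Cond}
Let $\Psi\ge0$ be a smooth bounded function of $v$ with bounded gradient. Let $\tau>0$ and $\mathcal E\in\mathbb R$. If
\[
F\Big(H+\Psi-\frac{\kappa\tau^2}4|\nabla\Psi|^2\Big)\ge F(H)+\mathcal E,
\]
then $\PP(\Psi=0)\le\exp\big(-\mathcal E/(T+\tau^{-1})\big)$.
\end{lemm}

\begin{proof}
Let $\rho$ be the Gibbs state of $H$, let $\chi=e^{-\tau\Psi/2}$, and let $z=\la\chi^2\ra_\rho$. Then $z\ge\PP(\Psi=0)$. The states
\[
\rho_1=z^{-1}\chi\rho\chi,\qquad\rho_2=z^{-1}\rho^{1/2}\chi^2\rho^{1/2}
\]
have the same nonzero eigenvalues, hence the same entropy. If $H\psi=E\psi$, then
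\[
\la\chi\psi|H\chi\psi\ra=E\|\chi\psi\|^2+\kappa\la\psi||\nabla\chi|^2\psi\ra .
\]
Summing over an eigenbasis with the Gibbs weights gives
\[
\la H\ra_{\rho_1}=\la H\ra_{\rho_2}+\frac{\kappa\tau^2}4\la|\nabla\Psi|^2\ra_{\rho_1}.
\]
Since $\rho_2\le z^{-1}\rho$ and the logarithm is operator monotone,
\[
\cF_H(\rho_2)-F(H)=T\,\Tr\,\rho_2(\log\rho_2-\log\rho)\le T\log z^{-1}.
\]
Also $\la e^{\tau\Psi}\ra_{\rho_1}=z^{-1}$, so Jensen's inequality gives $\la\Psi\ra_{\rho_1}\le\tau^{-1}\log z^{-1}$. Using $\rho_1$ as a trial state in the hypothesis, we obtain $\mathcal E\le(T+\tau^{-1})\log z^{-1}$.
\end{proof}

\subsection{From walls to long-range order}

Let $s:\Lambda\to\{\pm1\}$ be nonconstant. Its \emph{wall} $\partial s$ is the set of nearest-neighbor bonds $xy$ with $s_x\ne s_y$. Let $\Gamma_0=\Gamma_0(s)$ be the set of endpoints of these bonds. Put
\[
\varrho(x)=\mathrm{dist}(x,\Gamma_0),\qquad\Gamma_k=\{x:\varrho(x)\le k\}.
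\]
Then $|\Gamma_k|\le2(2k+1)^d|\partial s|$.

\begin{lemm}\label{Count}
There is $C_0=C_0(d)$ with the following property. Let $R\in\mathbb N$ and $b\ge C_0\log(2R)$. Suppose that, for every nonconstant $s$,
\[
\PP\big(\sigma=s\text{ on }\Gamma_R(s)\big)\le e^{-b|\partial s|}.
\]
If $L\ge L_0(d,R)$, then $\PP(\sigma_x\ne\sigma_y)\le e^{-b/2}$ for all $x,y\in\Lambda$.
\end{lemm}

The proof is in Appendix \ref{AppCount}.

\section{The Hamiltonian as a sum of squares}\label{SecSOS}

In this section and the next, a constant is called \emph{admissible} if it lies between $\delta^{K'}$ and $\delta^{-K'}$, for some $K'$ depending only on $d$, $r$ and the $t_j$. For instance, $\Delta$ and $\lambda$ are admissible. The letter $C$ denotes an admissible constant that may change from line to line. We assume $\vt\le\delta^K$ and fix $K$ last. Thus any given positive power of $\vt$ may be taken smaller than any given admissible constant.

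\subsection{One-particle operators}

We regard $\eps$, $v$ and $m$ as diagonal matrices. Note that $\eps h=-h\eps$. Define
\[
D_+=h+\Delta\eps,\qquad\Omega=(h^2+\Delta^2)^{1/2}=|D_+|,\qquad P=\tfrac12(1+\Omega^{-1}D_+).
\]
The matrix $\Omega$ commutes with $h$ and $\eps$. The Foldy--Wouthuysen matrix \cite{FW} is
\[
U=\big(2\Omega(\Omega+\Delta)\big)^{-1/2}(\Omega+\eps D_+).
\]
Direct multiplication shows that $U$ is real orthogonal and that $UD_+=\eps\Omega U$. Hence $P=U^*1_{\rm e}U$, where $1_{\rm e}$ and $1_{\rm o}$ project on the even and odd sites.

\begin{lemm}\label{Decay}
There is an admissible $\mu\le1$ such that the entries of each of the matrices $\Omega^{\pm1}$, $\Omega\pm h$, $P$, $U$, $\Omega U^*$, $U\Omega^{-1}$ and $U(\Omega\pm h)$ are bounded by $Ce^{-\mu|x-y|}$. Moreover, $\Omega^{-1}_{00}\to2/\lambda$ as $L\to\infty$.
\end{lemm}

\begin{proof}
Each matrix has the form $f_1(h)+\eps f_2(h)$. The functions $f_i(z)$ are built from $z$ and $(z^2+\Delta^2)^{1/2}$. Choose $\mu$ so that $|\mathrm{Im}\,E(k)|\le\Delta/2$ when all $|\mathrm{Im}\,k_j|\le2\mu$. In this region $\mathrm{Re}\,(E(k)^2+\Delta^2)\ge3\Delta^2/4$, so $f_i(E(k))$ is analytic and bounded by $C$. Shifting the contour in the Fourier integral bounds the kernel on $\mathbb Z^d$ by $Ce^{-2\mu|x-y|}$. The kernel on $\Lambda$ is its periodization. The last claim follows from \eqref{gap}.
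\end{proof}

\subsection{The identity}

Let $D=h+v$. For each species, with the index $\alpha$ suppressed, define
\[
A_x=\big((\Omega+D)c\big)_x,\qquad B_x=\big((\Omega-D)c\big)_x .
\]
These operators depend on the phonons only through $v_x$. With $J=\Omega^{-1}/4$ and $X\subseteq\Lambda$, set
\[
\sq_{xy}=\frac1N\sum_\alpha\big(A^*_{x\alpha}A_{y\alpha}+B_{x\alpha}B^*_{y\alpha}\big),\qquad\se_x=\sq_{xx},\qquad Q_X=\sum_{x,y\in X}J_{xy}\sq_{xy},\qquad Q=Q_\Lambda .
\]

\begin{Prop}\label{SOS}
For $L$ large, depending only on $\lambda$, $\omega/N$ and the $t_j$,
\[
H=\kappa\sum_xp_x^2+NQ+W'+\mathrm{const},
\]
where $W'$ satisfies {\bf (A)} with $\vt$ in place of $\eta$.
\end{Prop}

\begin{proof}
Let $S_v=\Omega+D\Omega^{-1}D$, so that $(\Omega\pm D)\Omega^{-1}(\Omega\pm D)=S_v\pm2D$. For one species,
\[
\sum_{x,y}\Omega^{-1}_{xy}(A_x^*A_y+B_xB_y^*)=c^*(S_v+2D)c+\Tr(S_v-2D)-c^*(S_v-2D)c .
\]
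The right side equals $4(c^*Dc-\frac12\Tr D)+\Tr S_v$. The sum of $c^*Dc-\frac12\Tr D$ over the species is the hopping term plus $\sum_xv_x\dn_x$.

The matrix $h\Omega^{-1}$ anticommutes with $\eps$, so its diagonal vanishes. Therefore $\Tr S_v=\mathrm{const}+\Omega^{-1}_{00}\sum_xv_x^2$. The identity follows, with
\[
W'=W+N\Big(\frac1{2\lambda}-\frac{\Omega^{-1}_{00}}4\Big)\sum_xv_x^2 .
\]
By Lemma \ref{Decay}, the bracket is at most $\omega/N$ in modulus for large $L$.
\end{proof}

In any state the matrix $(\la\sq_{xy}\ra)$ is positive semi-definite. Also $c_0\le J\le C$ with $c_0=1/(4\|\Omega\|)$. Hence
\begin{equation}\label{Qe}
c_0\sum_{x\in X}\la\se_x\ra\le\la Q_X\ra\le C\sum_{x\in X}\la\se_x\ra,\qquad|\la\sq_{xy}\ra|\le\tfrac12\la\se_x+\se_y\ra .
\end{equation}

\subsection{Local bounds}

The operators $\tilde c=Uc$ satisfy the canonical anticommutation relations. Let $\nu_{x\alpha}=\tilde c^*_{x\alpha}\tilde c_{x\alpha}$ for even $x$, and $\nu_{x\alpha}=\tilde c_{x\alpha}\tilde c^*_{x\alpha}$ for odd $x$. The fermionic ground state for the potential $v=\Delta\eps$ is the state in which all $\nu_{x\alpha}$ vanish. We measure the local deviation from this mean-field state by
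\[
\sk_x=(m_x-\Delta)^2+\frac1N\sum_\alpha\nu_{x\alpha}.
\]
Note that $\se_x+\sk_x\le C(1+v_x^2)$.

\begin{lemm}\label{Local}
For each fixed $v$, the following hold as inequalities between fermionic operators.
\begin{itemize}
\item[\rm (i)] $(m_x\mp\Delta)^2\le C\big(\se_x+\varphi(\pm m_x/\Delta)\big)$.
\item[\rm (ii)] $1\le C\big(\se_x+\se_y+\varphi(m_x/\Delta)+\varphi(-m_y/\Delta)\big)$ if $|x-y|=1$.
\item[\rm (iii)] $\se_x\le C\sum_ye^{-\mu|x-y|}\sk_y$.
\item[\rm (iv)] $\sk_x\le C\sum_ye^{-\mu|x-y|}\big(\se_y+\varphi(m_y/\Delta)\big)$.
\end{itemize}
\end{lemm}

\begin{proof}
For each species the anticommutator $\{A_x,B_y^*\}$ is the number
\[
z_{xy}=\big((\Omega+D)(\Omega-D)\big)_{xy}=\big(\Delta^2-v^2-hv-vh+[v,\Omega]\big)_{xy}.
\]
Thus $|z_{xy}|\,\|\psi\|\le\|A_x\|\,\|B_y^*\psi\|+\|B_y\|\,\|A_x\psi\|$ for every vector $\psi$. Moreover $\|A_x\|,\|B_x\|\le C(\Delta+|m_x|)$. Averaging over the species gives
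\begin{equation}\label{zxy}
z_{xy}^2\le C(\Delta+|m_x|+|m_y|)^2(\se_x+\se_y).
\end{equation}

(i) Since $z_{xx}=\Delta^2-m_x^2$, we get $(|m_x|-\Delta)^2\le C\se_x$. Now apply the elementary inequality $(u-\Delta)^2\le9(|u|-\Delta)^2+8\Delta^2\varphi(u/\Delta)$ to $u=\pm m_x$.

(ii) If $|m_x-\Delta|>\Delta/2$ or $|m_y+\Delta|>\Delta/2$, use (i). Otherwise, note that $\Omega_{xy}=0$ because $\Omega$ commutes with $\eps$. So $|z_{xy}|=|h_{xy}|\,|m_x-m_y|\ge\Delta\min_jt_j$, and \eqref{zxy} applies.

(iii), (iv) We have $\Omega+D_+=2\Omega P$, $\Omega-D_+=2\Omega(1-P)$ and $D=D_++\eps(m-\Delta)$. Therefore
\[
A=2\Omega U^*1_{\rm e}\tilde c+\eps(m-\Delta)c,\qquad B=2\Omega U^*1_{\rm o}\tilde c-\eps(m-\Delta)c .
\]
Lemma \ref{Decay} and the Cauchy--Schwarz inequality give (iii). Solving for $\tilde c$, we find
\[
1_{\rm e}\tilde c=\tfrac12U\Omega^{-1}\big(A-\eps(m-\Delta)c\big),\qquad1_{\rm o}\tilde c=\tfrac12U\Omega^{-1}\big(B+\eps(m-\Delta)c\big).
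\]
In the same way, these formulas and (i) give (iv).
\end{proof}

\subsection{Resetting a region}

Let $\rho^\circ_x$ be the Gibbs state of the single oscillator $\kappa p_x^2+N(m_x-\Delta)^2/2\lambda$. Its frequency is $\omega$, so
\begin{equation}\label{var}
\la(m_x-\Delta)^2\ra_{\rho_x^\circ}=\frac{\lambda\omega}{2N}\coth\frac\omega{2T}\le\lambda\vt .
\end{equation}
For every state $\rho_x$ of this oscillator and every $0<\zeta\le1$, we claim that
\begin{equation}\label{osc}
\la\kappa p_x^2\ra_{\rho_x^\circ}-TS(\rho_x^\circ)\le\la\kappa p_x^2\ra_{\rho_x}-TS(\rho_x)+\frac{\zeta^2N}{2\lambda}\la v_x^2\ra_{\rho_x}+T\log\frac1\zeta+\frac\omega2 .
\end{equation}
Indeed, $f(\zeta)=T\log\big(2\sinh(\zeta\omega/2T)\big)$ is the free energy of $\kappa p_x^2+\zeta^2Nv_x^2/2\lambda$. The left side is at most $f(1)$, and the first three terms on the right sum to at least $f(\zeta)$. Finally, $\sinh u/\sinh\zeta u\le e^u/\zeta$ for $u>0$.

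Let $G\subseteq\Lambda$. Order the modes $\tilde c_{x\alpha}$ so that those with $x\in G$ come last. The Hilbert space then factorizes. The first factor carries the modes $\tilde c_{x\alpha}$ and the oscillators with $x\notin G$. Given a state $\rho$, define $\rho^G$ as the tensor product of three states: the restriction of $\rho$ to the first factor, the pure state with $\nu_{x\alpha}=0$ for $x\in G$, and $\bigotimes_{x\in G}\rho_x^\circ$.

\begin{lemm}\label{Reset}
Suppose that $\la v_x^2\ra_\rho\le C$ for all $x$. Then the same holds for $\rho^G$, and we have the following.
\begin{itemize}
\item[\rm (i)] $\la\kappa\sum_xp_x^2\ra_{\rho^G}-TS(\rho^G)\le\la\kappa\sum_xp_x^2\ra_\rho-TS(\rho)+CN|G|\vt^{1/2}$.
\item[\rm (ii)] $\la\sk_x\ra_{\rho^G}\le\lambda\vt$ for $x\in G$, and $\la\sk_x\ra_{\rho^G}=\la\sk_x\ra_\rho$ for $x\notin G$.
\item[\rm (iii)] Let $g_x=\sum_{z\in G}e^{-\mu|x-z|}$. If $x$ and $y$ are at distance greater than $r$ from $G$, then
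\[
|\la\sq_{xy}\ra_{\rho^G}-\la\sq_{xy}\ra_\rho|\le C(g_x+g_y),\qquad|\la W'_x\ra_{\rho^G}-\la W'_x\ra_\rho|\le CNg_x .
\]
\end{itemize}
\end{lemm}

\begin{proof}
The bound on $\la v_x^2\ra_{\rho^G}$ and (ii) follow from the definition and \eqref{var}.

(i) By subadditivity, $S(\rho)$ is at most the entropy of the first factor, plus $N|G|\log2$, plus the entropies of the oscillators in $G$. Apply \eqref{osc} with $\zeta=\vt^{1/2}$ to each of these oscillators.

(iii) Both observables are sums of terms $w\,c^\#(f_1)\cdots c^\#(f_k)$, where $c^\#$ is $c$ or $c^*$. Here $w$ depends only on oscillators outside $G$. Each $f_i$ is $\delta_u$ or $(\Omega\pm h)\delta_u$, for a site $u$ within distance $r$ of $x$ or $y$. Write $c^\#(f_i)=\tilde c^\#(Uf_i)$. If every $Uf_i$ is replaced by $(1-1_G)Uf_i$, the two states agree on the resulting operator. By Lemma \ref{Decay}, the replacement changes the $i$th factor in norm by $\|1_GUf_i\|\le Cg_u$. The second moments of $v$ control $\sum\la|w|\ra$.
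\end{proof}

\begin{lemm}\label{Apriori}
Let $\Psi=NM\sum_{x\in X}\varphi(s_xm_x/\Delta)$, where $X\subseteq\Lambda$, $s_x=\pm1$, and $M$ is admissible. In the Gibbs state $\rho$ of $H+\Psi$ we have $\la v_x^2\ra_\rho\le C$ for all $x$. If $\Psi=0$, then also $\la\se_x\ra_\rho\le C\vt^{1/2}$ for all $x$.
\end{lemm}

\begin{proof}
Choose $x$ so that $u^2=\la v_x^2\ra_\rho$ is maximal. Trace out the oscillator at $x$ and replace it by $\rho_x^\circ$. This cannot lower $\cF_{H+\Psi}$. Using \eqref{HS}, subadditivity, and \eqref{osc} with $\zeta^2=1/2$, we get
\[
0\le-\frac{Nu^2}{4\lambda}+\frac{Nu}2+CN+CN\vt(1+u^2).
\]
Hence $u^2\le C$.

Now let $\Psi=0$, and compare $\rho$ with $\rho^\Lambda$. By \eqref{Qe} and Lemmas \ref{Local} (iii) and \ref{Reset} (ii), we have $\la Q\ra_{\rho^\Lambda}\le C\vt|\Lambda|$. Proposition \ref{SOS} and Lemma \ref{Reset} (i) then give $\la Q\ra_\rho\le C\vt^{1/2}|\Lambda|$. The claim follows from \eqref{Qe} and translation invariance.
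\end{proof}

\section{The cost of a wall at arbitrary coupling}\label{SecWall}

\subsection{Statement of the result}

\begin{Thm}\label{Wall}
There are admissible constants $c_*$, $M$ and $R\in\mathbb N$, and an exponent $K$, with the following property. For nonconstant $s$, define
\[
\Psi_s=NM\sum_{x\in\Gamma_R(s)}\varphi(s_xm_x/\Delta).
\]
If $\vt\le\delta^K$ and $L$ is as in Proposition \ref{SOS}, then $F(H+\Psi_s)\ge F(H)+c_*N|\partial s|$.
\end{Thm}

\subsubsection*{\it Proof of Theorem \ref{MainA} assuming Theorem \ref{Wall}}

We have $\kappa|\nabla\Psi_s|^2\le CN\omega^2|\partial s|$ and $\omega\le N\vt$. So we can choose $\tau=1/(CN\vt)$ such that $\frac14\kappa\tau^2|\nabla\Psi_s|^2\le\frac12c_*N|\partial s|$. The function $\Psi_s$ vanishes when $\sigma=s$ on $\Gamma_R$. Lemma \ref{Cond} therefore gives the hypothesis of Lemma \ref{Count} with $b=1/(C\vt)$. For $K$ and $L$ large, it follows that
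\begin{equation}\label{signs}
\PP(\sigma_x\ne\sigma_y)\le\vt\qquad\text{for all }x,y .
\end{equation}

It remains to pass from phonons to fermions. Fix $x\ne y$, and let $I$ be the indicator of $\{\sigma_x=\sigma_y=1\}$. It commutes with all fermionic operators. By \eqref{signs}, $\la I\varphi(m_z/\Delta)\ra_\Lambda\le\vt$ for every $z$. Lemmas \ref{Local} (iv) and \ref{Apriori} then give $\la I\sk_z\ra_\Lambda\le C\vt^{1/2}$.

Write $c=\xi+\xi'^*$, where $\xi=Pc=U^*1_{\rm e}\tilde c$ and $\xi'^*=(1-P)c=U^*1_{\rm o}\tilde c$. The operators $\xi,\xi'$ annihilate the mean-field state. By Lemma \ref{Decay},
\begin{equation}\label{quasi}
\frac1N\sum_\alpha\big\la I(\xi^*_{z\alpha}\xi_{z\alpha}+\xi'^*_{z\alpha}\xi'_{z\alpha})\big\ra_\Lambda\le C\vt^{1/2}\qquad\text{for all }z .
\end{equation}
Put the product $(c^*_{x\alpha}c_{x\alpha}-\frac12)(c^*_{y\beta}c_{y\beta}-\frac12)$ in normal order with respect to $\xi$ and $\xi'$. The constant term is its expectation in the mean-field state, which is
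\[
\eps_x\eps_y(\Delta\Omega^{-1}_{00}/2)^2-\delta_{\alpha\beta}P_{xy}^2 .
\]
There are boundedly many other terms, with bounded coefficients. Each begins with a creation operator or ends with an annihilation operator, and all its factors have norm at most one. Average over $\alpha,\beta$, and use the Cauchy--Schwarz inequality and \eqref{quasi}. This gives
\[
\Big|N^{-2}\la I\dn_x\dn_y\ra_\Lambda-\eps_x\eps_y(\Delta\Omega^{-1}_{00}/2)^2\la I\ra_\Lambda\Big|\le C\vt^{1/4}+Ce^{-\mu|x-y|}.
\]
Translation by $e_1$ reverses the staggering, so the same bound holds for the event $\{\sigma_x=\sigma_y=-1\}$. The remaining event has probability at most $\vt$. Finally, $\Delta\Omega^{-1}_{00}/2\to\Delta/\lambda$. Thus the left side of \eqref{LROA} is at most $C\vt^{1/4}$, which is at most $\vt^{1/5}$ for large $K$. \qed

\subsection{Proof of Theorem \ref{Wall}}

Let $n=|\partial s|$. Let $\ell>r$ be a large integer, and put $R=10\ell^2$. The numbered constants $C_1,\dots,C_5$ below come only from \eqref{Qe} and Lemmas \ref{Decay} and \ref{Local}. They do not depend on $M$ or $\ell$, and they will determine $M$. The unnumbered constants $C$ may depend on $M$, but not on $\ell$. Define the error term
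\[
\mathfrak r=nR^d\big(\vt^{1/2}+e^{-\mu\ell/4}\big).
\]
We write $u\lesssim u'$ if $u\le u'+C\mathfrak r$, and $u\approx u'$ if $|u-u'|\le C\mathfrak r$. We use repeatedly that
\begin{equation}\label{tail}
\sum_{z\in\Gamma_R}\ \sum_{x:\,|x-z|>\ell}e^{-\mu|x-z|/2}\le C\mathfrak r .
\end{equation}

Let $\rho$ be the Gibbs state of $H+\Psi_s$. By Lemma \ref{Apriori}, the expectations of $v_x^2$, $\se_x$ and $\sk_x$ are bounded by $C$. The same will hold in the two states constructed from $\rho$. Set
\[
E_k=\sum_{x\in\Gamma_k}\la\se_x\ra_\rho,\qquad\Phi=\sum_{x\in\Gamma_R}\la\varphi(s_xm_x/\Delta)\ra_\rho .
\]
Summing Lemma \ref{Local} (ii) over the wall gives
\begin{equation}\label{nE}
n\le C_1(E_0+\Phi).
\end{equation}

\subsubsection*{\it Step 1: Choice of the cut}

Let $\theta>0$ be an admissible constant, to be fixed in Step 5. We claim that, for $\ell$ large, there is $j\in\{5\ell,15\ell,\dots,R-5\ell\}$ such that
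\begin{equation}\label{slice}
Z:=E_{j+5\ell}-E_{j-5\ell}\le\theta(E_j+n).
\end{equation}
Otherwise $E_k+n$ grows by a factor of at least $1+\theta$ in each of $\ell$ steps of length $10\ell$. Then
\begin{equation}\label{growth}
(1+\theta)^\ell n\le E_R+n\le CR^dn,
\end{equation}
which is false for large $\ell$. Fix such a $j$, and put
\[
G=\Gamma_j,\qquad Y=\Lambda\setminus\Gamma_{j+\ell}.
\]

\subsubsection*{\it Step 2: Translating the minus phase}

Define $\pi(x)=x$ if $s_x=1$, and $\pi(x)=x+e_1$ if $s_x=-1$ and $x\notin\Gamma_0$. This map is injective and preserves $s$. Extend it arbitrarily to a bijection of $\Lambda$. The remaining sites lie in $\Gamma_0$, and their images lie in $\Gamma_1$. So for all $x$,
\[
s_{\pi x}=s_x,\qquad|\varrho(\pi x)-\varrho(x)|\le1 .
\]

The substitution $(c_x,v_x,p_x)\mapsto(c_{\pi x},v_{\pi x},p_{\pi x})$ is unitarily implemented. Let $\hat\rho$ be the state in which the expectation of an observable is the $\rho$-expectation of the substituted observable. It has the same entropy and total phonon kinetic energy as $\rho$. For $x\notin\Gamma_0$, the substitution sends $m_x$ to $s_{\pi x}m_{\pi x}$. Hence
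\begin{equation}\label{phihat}
\la\varphi(m_x/\Delta)\ra_{\hat\rho}=\la\varphi(s_{\pi x}m_{\pi x}/\Delta)\ra_\rho\qquad(x\notin\Gamma_0).
\end{equation}

On the ball $\{z:|z-x|<\varrho(x)\}$, the map $\pi$ is a single translation. Therefore
\begin{equation}\label{What}
\la W'_x\ra_{\hat\rho}=\la W'_{\pi x}\ra_\rho\qquad(x\in Y).
\end{equation}
For the same reason, the substituted $A_x$ differs from $A_{\pi x}$ only through entries of $\Omega+h$ at distance at least $\varrho(x)$. The difference has norm at most $Ce^{-\mu\varrho(x)/2}$, and likewise for $B_x$. This gives
\begin{equation}\label{qhat}
|\la\sq_{xy}\ra_{\hat\rho}-\la\sq_{\pi x,\pi y}\ra_\rho|\le C\big(e^{-\mu\varrho(x)/2}+e^{-\mu\varrho(y)/2}\big).
\end{equation}

Let $x,y\in Y$. If $s_x=s_y$, then $J_{xy}=J_{\pi x,\pi y}$. If $s_x\ne s_y$, then both $|x-y|$ and $|\pi x-\pi y|$ are at least $\varrho(x)-1$. Combining these facts with \eqref{qhat} and \eqref{tail}, we obtain
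\begin{equation}\label{QY1}
\la Q_Y\ra_{\hat\rho}\approx\la Q_{\pi Y}\ra_\rho .
\end{equation}

\subsubsection*{\it Step 3: Removing the wall}

Our trial state is $\rho'=\hat\rho^{\,G}$. By \eqref{tail}, $\sum_{x\in Y}g_x\le C\mathfrak r$. So Lemma \ref{Reset} (iii) and \eqref{QY1} give
\begin{equation}\label{QY2}
\la Q_Y\ra_{\rho'}\approx\la Q_{\pi Y}\ra_\rho .
\end{equation}
Similarly, Lemma \ref{Reset} (iii) and \eqref{What} control the terms $W'_x$ with $x\in Y$. There are at most $|\Gamma_R|$ other terms, each with expectation at most $CN\vt$ in modulus. Hence $N^{-1}\la W'\ra_{\rho'}\approx N^{-1}\la W'\ra_\rho$. By Proposition \ref{SOS} and Lemma \ref{Reset} (i),
\begin{equation}\label{Fcomp}
N^{-1}\big(F(H)-\cF_H(\rho)\big)\le N^{-1}\big(\cF_H(\rho')-\cF_H(\rho)\big)\lesssim\la Q\ra_{\rho'}-\la Q\ra_\rho .
\end{equation}

\subsubsection*{\it Step 4: The energy at the cut}

For $X\subseteq\Gamma_R$, let $\partial_\ell X$ be the set of sites within distance $\ell$ of both $X$ and $X^c$. In $Q-Q_X-Q_{X^c}$, separate the pairs with $|x-y|\le\ell$ from the others. By \eqref{Qe} and \eqref{tail}, in either of the states $\rho,\rho'$,
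\begin{equation}\label{loc}
|\la Q-Q_X-Q_{X^c}\ra|\lesssim C_2\sum_{x\in\partial_\ell X}\la\se_x\ra .
\end{equation}

First apply this to $\rho$, with $X=(\pi Y)^c$. We have $\Gamma_{j+\ell-1}\subseteq X\subseteq\Gamma_{j+\ell+1}$, so $\partial_\ell X\subseteq\Gamma_{j+5\ell}\setminus\Gamma_{j-5\ell}$. With \eqref{Qe}, this gives
\begin{equation}\label{lower}
\la Q_{\pi Y}\ra_\rho+c_0E_j-C_2Z\lesssim\la Q\ra_\rho .
\end{equation}

Next apply \eqref{loc} to $\rho'$, with $X=Y^c$. We use in turn \eqref{Qe}, Lemma \ref{Local} (iii), Lemma \ref{Reset} (ii) and Lemma \ref{Local} (iv). Pairs of sites at distance greater than $\ell$ are handled by \eqref{tail}. We find
\begin{align*}
\la Q\ra_{\rho'}-\la Q_Y\ra_{\rho'}
&\lesssim C_3\sum_{x\in\Gamma_{j+2\ell}}\la\se_x\ra_{\rho'}
\lesssim C_4\sum_{x\in\Gamma_{j+3\ell}}\la\sk_x\ra_{\rho'}
\lesssim C_4\sum_{x\in\Gamma_{j+3\ell}\setminus\Gamma_j}\la\sk_x\ra_{\hat\rho}\\
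&\lesssim C_5\sum_{x\in\Gamma_{j+4\ell}\setminus\Gamma_{j-\ell}}\la\se_x+\varphi(m_x/\Delta)\ra_{\hat\rho}
\lesssim C_5(Z+\Phi).
\end{align*}
The last inequality uses \eqref{phihat} and \eqref{qhat}. Together with \eqref{QY2} and \eqref{lower}, this yields
\begin{equation}\label{gain}
\la Q\ra_{\rho'}-\la Q\ra_\rho\lesssim-c_0E_j+C_6(Z+\Phi),\qquad C_6=C_2+C_5 .
\end{equation}

\subsubsection*{\it Step 5: Choice of the constants}

By \eqref{slice} and \eqref{nE}, $Z\le\theta(1+C_1)(E_j+\Phi)$. Define $\theta$, $M$ and $c_*$ by
\[
C_6\theta(1+C_1)=c_0/2,\qquad M=c_0+C_6,\qquad c_*=c_0/(4C_1).
\]
By \eqref{nE}, the right side of \eqref{gain} is then at most
\[
-\frac{c_0}2(E_j+\Phi)+M\Phi\le-2c_*n+M\Phi .
\]
Since $\cF_H(\rho)+NM\Phi=F(H+\Psi_s)$, inequality \eqref{Fcomp} becomes
\[
F(H)\le F(H+\Psi_s)-2c_*Nn+CN\mathfrak r .
\]
Take $\ell=\lceil\delta^{-K_1}\rceil$. The constants $\theta$, $\mu$, $c_*$ and $C$ are admissible and independent of $\ell$. So for $K_1$ large, \eqref{growth} fails and $CR^de^{-\mu\ell/4}\le c_*/2$. Now $R$ is admissible, and for $K$ large we also have $CR^d\vt^{1/2}\le c_*/2$. Hence $C\mathfrak r\le c_*n$, which proves the theorem. \qed

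\section{The cost of a wall at strong coupling}\label{SecStrong}

\subsection{Statement of the result}

In this section $W=0$, and \eqref{strong} holds with $T_0\le1$. We introduce a further parameter $M\ge1$. Constants $C$ now depend only on $d$, $N$ and the $t_j$. The symbol $o(1)$ refers to $\lambda\to\infty$ at fixed $M$ and $T_0$, uniformly in all other parameters. In particular, $\omega/\lambda=o(1)$. Put
\[
t_*=\min_jt_j,\qquad\tau=\frac\lambda{T_0},\qquad\Psi_s=\frac M\lambda\sum_{x\in\Gamma_0(s)}\varphi(2s_xm_x/\lambda).
\]

\begin{Thm}\label{WallB}
There is $M$, depending only on $d$, $N$ and the $t_j$, with the following property. For each $T_0\in(0,1]$, all $\lambda\ge\lambda_0(T_0)$, all $L\ge4$ and every nonconstant $s$,
\[
F\Big(H+\Psi_s-\frac{\kappa\tau^2}4|\nabla\Psi_s|^2\Big)\ge F(H)+\frac{t_*^2}{2\lambda}|\partial s| .
\]
\end{Thm}

\subsection{Preliminaries}

Up to a constant, $H=\sum_x\sE_x+\sum_b\sT_b$. Here $\sT_b=-t_b\sum_\alpha(c^*_{x\alpha}c_{y\alpha}+c^*_{y\alpha}c_{x\alpha})$ for the bond $b=xy$, with $t_b=|h_{xy}|$, and
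\[
\sE_x=\kappa p_x^2+\frac N{2\lambda}\Big(v_x+\frac\lambda N\dn_x\Big)^2-\frac\omega2+\frac\lambda{2N}\Big(\frac{N^2}4-\dn_x^2\Big)\ge0 .
\]
Let $\sG_x$ be the projection on the set where $|\dn_x|=N/2$ and $|v_x+\lambda\dn_x/N|\le\lambda/8$. Let $\sB_x=1-\sG_x$. On the range of $\sG_x$ we have $3\lambda/8\le|v_x|\le5\lambda/8$ and $\dn_x=-\frac N2\,\mathrm{sign}\,v_x$.

The operator $c^*_{x\alpha}c_{y\alpha}$ with $x\ne y$ changes $\dn_x$ but not $v$. So it vanishes when compressed by $\sG_x\sG_y$. Hence, in any state and for any bounded function $w$ of $v$,
\begin{equation}\label{offd}
|\la w\,c^*_{x\alpha}c_{y\alpha}\ra|\le2\sup|w|\,\la\sB_x+\sB_y\ra^{1/2}\qquad(x\ne y).
\end{equation}

We also have
\begin{equation}\label{BE}
\lambda\sB_x\le256(\sE_x+\lambda^{-3}).
\end{equation}
To see this, fix the value of $\dn_x$. If $|\dn_x|<N/2$, then $\sE_x\ge\lambda/4$. Otherwise $\sE_x=\omega\mathcal N$, where $\mathcal N$ is the number operator of the displaced oscillator. Let $\mathbb E$ denote the Gaussian expectation in its ground state. Gross's inequality \cite{Gr} states that $\mathbb E(|f|^2\log|f|^2)\le2\la f|\mathcal Nf\ra$ when $\mathbb E|f|^2=1$. By the entropy inequality, it implies
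\[
V\le\omega\mathcal N+\frac\omega2\log\mathbb E\,e^{2V/\omega}
\]
for every bounded function $V$ of $v_x$. Take $V=\lambda\sB_x/256$. Since $\mathbb E\,\sB_x\le2e^{-\lambda/64\omega}$, the last term is at most $\omega e^{-\lambda/128\omega}$. By \eqref{strong}, this is at most $\lambda^{-3}$.

Fix $s$. For $\theta\in[0,1]$, and for $s'=s$ or $s'=+$ (the constant function $1$), define
\begin{gather*}
H(\theta,s')=H-(1-\theta)\sum_{b\in\partial s}\sT_b+\sum_{x\in\Gamma_0(s)}V_x^{s'},\\
V_x^{s'}=\frac M\lambda\varphi(2s'_xm_x/\lambda)-\frac{\kappa\tau^2M^2}{\lambda^4}\varphi'(2s'_xm_x/\lambda)^2 .
\end{gather*}
The operator in Theorem \ref{WallB} is $H(1,s)$. The last term of $V_x^{s'}$ is supported in $|v_x|\le\lambda/4$, so its modulus is at most $C(M/T_0)^2\omega^2\lambda^{-1}\sB_x$. By \eqref{BE},
\begin{equation}\label{Vlow}
V_x^{s'}\ge\frac M\lambda\varphi(2s'_xm_x/\lambda)-o(1)(\sE_x+\lambda^{-3}).
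\end{equation}

\begin{lemm}\label{AprioriB}
For large $\lambda$, the Gibbs state of $H(\theta,s')$ satisfies
\[
\la\sE_x\ra\le C/\lambda,\qquad\la\sB_x\ra\le C/\lambda^2\qquad\text{for all }x,
\]
and $\la\varphi(2s'_xm_x/\lambda)\ra\le C/M$ for $x\in\Gamma_0(s)$. The first two bounds also hold in the Gibbs state of $H$.
\end{lemm}

\begin{proof}
Trace out the fermions and the oscillator at $x$. Replace them by the Gibbs state of $\sE_x$ in the sector $\dn_x=-s'_x\eps_xN/2$. In the new state, the hopping terms touching $x$ have expectation zero. The new one-site state has $\la\sE_x\ra\le T$ and $\la\sE_x\ra-TS=T\log(1-e^{-\omega/T})$. By \eqref{BE} it also has $\la V_x^{s'}\ra\le M\lambda^{-1}\la\sB_x\ra\le o(1)/\lambda$.

For the old one-site state $\rho_x$, the variational principle gives
\[
\tfrac12\la\sE_x\ra-TS(\rho_x)\ge-T\log\Tr\,e^{-\sE_x/2T}\ge T\log(1-e^{-\omega/T})-(N+1)T\log2 .
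\]
The replacement cannot lower the free energy. By subadditivity, \eqref{offd} and \eqref{Vlow}, it follows that
\[
\tfrac14\la\sE_x\ra+\frac M\lambda\la\varphi(2s'_xm_x/\lambda)\ra\le C\max_y\la\sB_y\ra^{1/2}+\frac C\lambda .
\]
The second term on the left is absent if there is no potential at $x$. Choose $x$ to maximize $\la\sE_x\ra$, and use \eqref{BE}. This gives the first bound, and the other two follow.
\end{proof}

\subsubsection*{\it Proof of Theorem \ref{MainB} assuming Theorem \ref{WallB}}

We have $T+\tau^{-1}\le2T_0/\lambda$. Lemma \ref{Cond} gives the hypothesis of Lemma \ref{Count} with $R=1$ and $b=t_*^2/(4T_0)$. Fix $T_0$ so small that Lemma \ref{Count} applies and gives $\PP(\sigma_0\ne\sigma_x)\le1/8$. For large $\lambda$, Lemma \ref{AprioriB} gives $\la\sB_0+\sB_x\ra_\Lambda\le1/8$.

The variables $v_y$ and $\dn_y$ all commute. Outside an event of probability at most $1/4$, we have $\eps_x\dn_0\dn_x=N^2/4$. On that event the product is at least $-N^2/4$. Hence its expectation is at least $N^2/8$. \qed

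\subsection{The hopping energy across the wall}

\begin{lemm}\label{Hop}
Let $b=xy\in\partial s$, and let $\sO_b=\sG_x\sG_y1_{\{v_xv_y<0\}}$. In the Gibbs state of $H(\theta,s')$,
\[
\la\sT_b\ra=-2\theta Nt_b^2\Big\la\frac{\sO_b}{|v_x-v_y|}\Big\ra+\frac{o(1)}\lambda .
\]
\end{lemm}

\begin{proof}
Fix a smooth function $\chi$ with values in $[0,1]$, equal to $1$ on $[\frac38,\frac58]$ and supported in $[\frac14,\frac34]$. Put
\begin{gather*}
\chi_\pm=\chi(\pm v_x/\lambda)\chi(\mp v_y/\lambda),\qquad f_\pm=\frac{\chi_\pm}{v_x-v_y},\qquad f=f_++f_-,\\
X=\sum_\alpha(c^*_{x\alpha}c_{y\alpha}-c^*_{y\alpha}c_{x\alpha}).
\end{gather*}
The $k$th derivatives of $f_\pm$ are bounded by $C\lambda^{-1-k}$ for $k\le2$.

In the Gibbs state, $\la[H(\theta,s'),fX]\ra=0$. We have
\[
\Big[\sum_zv_z\dn_z,X\Big]=-\frac{v_x-v_y}{t_b}\,\sT_b,\qquad[\theta\sT_b,X]=2\theta t_b(\dn_x-\dn_y).
\]
The other hopping terms contribute operators $fc^*_{z\alpha}c_{z'\alpha}$ with $z\ne z'$. By \eqref{offd} and Lemma \ref{AprioriB}, their expectations are $O(\lambda^{-2})$. With $\mathsf Y_\pm=[\kappa p_x^2+\kappa p_y^2,f_\pm]$, we obtain
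\begin{equation}\label{comm}
t_b^{-1}\la(\chi_++\chi_-)\sT_b\ra=2\theta t_b\la f(\dn_x-\dn_y)\ra+\la(\mathsf Y_++\mathsf Y_-)X\ra+O(\lambda^{-2}).
\end{equation}
We examine the three expectations in turn.

The self-adjoint operator $(1-\chi_+-\chi_-)\sT_b$ annihilates the range of $\sG_x\sG_y$. Indeed, on this range either $\chi_++\chi_-=1$, or the two sites are both full or both empty. So its expectation is $O(\la\sB_x+\sB_y\ra)=O(\lambda^{-2})$. The left side of \eqref{comm} is therefore $t_b^{-1}\la\sT_b\ra+O(\lambda^{-2})$.

On the range of $\sG_x\sG_y$ we have $f(\dn_x-\dn_y)=-N\sO_b/|v_x-v_y|$. The complement contributes $O(\lambda^{-3})$.

The operator $\mathsf Y_+$ is an antisymmetric first-order differential operator, with coefficients supported in $\mathrm{supp}\,f_+$. It commutes with the fermions. Since $\kappa\la p_x^2\ra\le\la\sE_x\ra+\omega/2$,
\[
\la\mathsf Y_+^*\mathsf Y_+\ra^{1/2}\le C\kappa\lambda^{-3}+C\kappa^{1/2}\lambda^{-2}(\lambda^{-1}+\omega)^{1/2}=o(1).
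\]
Let $\Pi$ project on the sector where $x$ is empty and $y$ is full. Then $\Pi X\Pi=0$, so $X=(1-\Pi)X+\Pi X(1-\Pi)$. On $\mathrm{supp}\,f_+$ we have $1-\Pi\le\sB_x+\sB_y$. In each of the two terms, let $\mathsf Y_+$ act on the side that does not carry $1-\Pi$. The Cauchy--Schwarz inequality gives
\[
|\la\mathsf Y_+X\ra|\le C\la\sB_x+\sB_y\ra^{1/2}\la\mathsf Y_+^*\mathsf Y_+\ra^{1/2}=o(1)/\lambda .
\]
The same bound holds for $\mathsf Y_-$. Inserting these estimates in \eqref{comm} proves the lemma.
\end{proof}

\subsection{Proof of Theorem \ref{WallB}}

Let $n=|\partial s|$. On the range of $\sO_b$ we have $3\lambda/4\le|v_x-v_y|\le5\lambda/4$ and $\sigma_x=\sigma_y$. For $b=xy\in\partial s$,
\begin{align*}
\sO_b&\le\varphi(2s_xm_x/\lambda)+\varphi(2s_ym_y/\lambda),\\
1-\sO_b&\le\sB_x+\sB_y+\varphi(2m_x/\lambda)+\varphi(2m_y/\lambda).
\end{align*}
By Lemma \ref{AprioriB}, $\la\sO_b\ra\le C/M$ when $s'=s$, and $\la\sO_b\ra\ge1-C/M-o(1)$ when $s'=+$.

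Now $\frac d{d\theta}F(H(\theta,s'))=\sum_{b\in\partial s}\la\sT_b\ra$. Integrating Lemma \ref{Hop} over $\theta$, we find
\begin{align*}
F(H(1,s))-F(H(0,s))&\ge-\frac n\lambda\Big(\frac CM+o(1)\Big),\\
F(H(1,+))-F(H(0,+))&\le-\frac n\lambda\Big(\frac45t_*^2-\frac CM-o(1)\Big).
\end{align*}

At $\theta=0$ no bond joins $\{s=1\}$ to $\{s=-1\}$. Apply the transformation $c_{x\alpha}\mapsto\eps_xc^*_{x\alpha}$, $v_x\mapsto-v_x$, $p_x\mapsto-p_x$ at the sites with $s_x=-1$. It is unitarily implemented, and it maps $H(0,s)$ to $H(0,+)$. So these two operators have the same free energy.

Finally, use the Gibbs state of $H(1,+)$ as a trial state for $H$. By \eqref{Vlow} and Lemma \ref{AprioriB}, $F(H(1,+))\ge F(H)-o(1)n/\lambda$. Altogether,
\[
F(H(1,s))\ge F(H)+\frac n\lambda\Big(\frac45t_*^2-\frac CM-o(1)\Big).
\]
Choose $M$ so that $C/M\le t_*^2/5$, and then take $\lambda$ large. \qed

\appendix

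\section{Proof of Lemma \ref{Count}}\label{AppCount}

Call two bonds \emph{linked} if an endpoint of one is within distance $R$ of an endpoint of the other. Each bond is linked to at most $\mathcal D=4d(2R+1)^d$ bonds. Hence there are at most $(e\mathcal D)^n$ connected sets of $n$ bonds containing a given bond.

Decompose $\partial\sigma$ into connected components $\gamma$. Let $\bar\gamma$ be the set of sites within distance $R$ of an endpoint of a bond of $\gamma$. The set $\bar\gamma$ is connected, and no bond of another component has an endpoint in it. Any two bonds of a plaquette are linked. So each $\gamma$ contains an even number of bonds of every plaquette.

Call $\gamma$ \emph{small} if its endpoints lie in a cube of side at most $L/2$, and let $\Box_\gamma$ be a smallest such cube. The diameter of $\gamma$ is at most $2R|\gamma|$. So $\Box_\gamma$ has side at most $4R|\gamma|$, and a component that is not small has more than $L/8R$ bonds.

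Let $\gamma$ be small. Modulo two, the closed paths on the torus are generated by the plaquettes and by $d$ straight loops. Since $d\ge2$, these loops can be chosen to avoid $\Box_\gamma$. Thus every closed path uses bonds of $\gamma$ an even number of times, and there is $s_\gamma:\Lambda\to\{\pm1\}$ with $\partial s_\gamma=\gamma$. The complement of $\Box_\gamma$ is connected, so we may take $s_\gamma=1$ there. The function $\sigma s_\gamma$ has no wall in $\bar\gamma$. Hence $\sigma=s_\gamma$ or $\sigma=-s_\gamma$ on $\bar\gamma=\Gamma_R(s_\gamma)$. By hypothesis, a given small $\gamma$ occurs with probability at most $2e^{-b|\gamma|}$.

Suppose that all components are small. Then $\sigma=\pm\prod_\gamma s_\gamma$. So $\sigma_x\ne\sigma_y$ forces $x$ or $y$ to lie in some $\Box_\gamma$. This case has probability at most
\begin{equation}\label{small}
8d\sum_{n\ge1}(8Rn+1)^d(e\mathcal De^{-b})^n .
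\end{equation}

Suppose next that some component is not small. Let $\gamma^*$ be the union of all such components, and put $s=\sigma\prod_{\gamma\text{ small}}s_\gamma$. Then $\partial s=\gamma^*$. If $\gamma'$ is not small and $\gamma$ is small, then $s_\gamma$ is constant on $\bar\gamma'$. The constant is $1$, because $\bar\gamma'$ is not contained in $\Box_\gamma$. Therefore $\sigma=s$ on $\Gamma_R(s)$. The set $\gamma^*$ determines $s$ up to sign. Summing over all nonempty families of components that are not small, we bound the probability of this case by
\begin{equation}\label{large}
2\exp\Big(dL^d\sum_{n>L/8R}(e\mathcal De^{-b})^n\Big)-2 .
\end{equation}

If $b\ge C_0\log(2R)$ with $C_0$ large, then \eqref{small} is at most $\frac12e^{-b/2}$. The same holds for \eqref{large} when $L\ge L_0(d,R)$. \qed

\end{document}
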